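\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{construction}{Construction}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{{\mathcal G}}

\begin{document}
\title[Decomposing expanders and generalized polygons]{Decomposing expanders and generalized polygons into cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C45, 05C70; Secondary 05C48, 51E12}

\begin{abstract}
We show that a $d$-regular graph of order $v$ with normalized spectral gap $\kappa$ decomposes into hamiltonian cycles and at most one perfect matching whenever $d\ge(\kappa^{-1}\log v)^C$, where $C$ is an absolute constant. The hamiltonian cycles may be replaced by any prescribed $2$-factors of girth at least $(\kappa^{-1}\log v)^C$, bipartite if the graph is. A similar result holds for digraphs. Consequently the flags of every projective plane, generalized quadrangle or generalized hexagon of large odd order can be partitioned into hamiltonian cycles, and the pancyclicity conjecture of Lazebnik, Mellinger and Vega holds for all but finitely many generalized polygons.
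\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is about cycles in sparse regular graphs, and especially in the incidence graphs of finite geometries. We begin with the terminology needed to state the questions.

Graphs are finite and simple. Digraphs have no loops or repeated arcs, but may have opposite arcs. A digraph is {\it $d$-regular} if every indegree and outdegree is $d$. A graph or digraph {\it decomposes into} $F_1,\ldots,F_r$ if its edges can be partitioned into subgraphs isomorphic to $F_1,\ldots,F_r$. When all of these are hamiltonian cycles we speak of a {\it hamiltonian decomposition}. Logarithms are to the base $2$. We write $\|A\|$ for the operator norm of a matrix and $\sigma_2(A)$ for its second largest singular value.

Let $G$ be a $d$-regular graph. From the list of its eigenvalues delete one copy of $d$ and, if $G$ is bipartite, one copy of $-d$. If $\lambda$ is the largest absolute value of the remaining ones, we call $1-\lambda/d$ the {\it gap} of $G$. The {\it gap} of a $d$-regular digraph with adjacency matrix $A$ is $1-\sigma_2(A)/d$.

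The {\it Levi graph} of a geometry of points and lines is its bipartite incidence graph. Its edges are the {\it flags} of the geometry, and its $2k$-cycles are the {\it $k$-gons}. A finite geometry is a {\it generalized $n$-gon of order $s$} if this graph has diameter $n$, girth $2n$ and all degrees equal to $s+1$. There are then $p=1+s+\cdots+s^{n-1}$ points and as many lines. For $s\ge2$ and $n\ge3$, Feit and Higman \cite{FH} proved that $n\in\{3,4,6\}$. The case $n=3$ is that of projective planes.

Lazebnik, Mellinger and Vega \cite{LMV} proved that a finite projective plane contains $k$-gons for all $k$ from $3$ to the number of its points. Their paper records two open questions. One, whether every finite partial plane embeds in a finite projective plane, was recently answered affirmatively by Conant, Freitag, Mubayi and Terry \cite{CFMT}. For the other they conjectured a positive answer.

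\medskip

\noindent{\bf Problem 1.} {\it Does a generalized $n$-gon of order $s\ge2$, $n\ge 3$, contain a $k$-gon for every $k$ with $n\le k\le p$?}

\medskip

In the classical plane much more can be true. If $q$ is odd and $q^2+q+1$ is prime, then pairing off the elements of a Singer difference set \cite{Singer} gives a hamiltonian decomposition of the Levi graph of $PG(2,q)$. An arbitrary generalized polygon comes with no group, but its Levi graph has a large gap. This suggests a more general question.

\medskip

\noindent{\bf Problem 2.} {\it When does a spectral gap force a regular graph to decompose into hamiltonian cycles, or into other prescribed $2$-factors?}

\medskip

The existence of one hamiltonian cycle is well understood. Krivelevich and Sudakov \cite{KS} found one when $d/\lambda$ is roughly logarithmic in the order of the graph. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} showed that a large constant ratio suffices. For graphs of polylogarithmic degree with much weaker expansion, see Brada\v c and Janzer \cite{BJ}. When $d/\lambda\to\infty$, almost all edges can be covered by edge-disjoint hamiltonian cycles \cite{DKLMPS}.

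Exact decompositions are harder. K\"uhn and Osthus \cite{KO} obtained hamiltonian decompositions of robust expanders whose degree is linear in the order, and so proved Kelly's conjecture for large regular tournaments. Decomposing a complete graph into copies of a given $2$-factor is the Oberwolfach problem. It was solved for large orders by Glock, Joos, Kim, K\"uhn and Osthus \cite{GJKKO}, and Keevash and Staden \cite{KSt} extended the solution to arbitrary lists of $2$-factors in dense quasirandom graphs. Among sparse graphs, hamiltonian decompositions are known for random regular graphs \cite{KW} and for various families with special structure. We know of no earlier theorem that derives one from expansion alone in a graph as sparse as the Levi graph of a plane.

We answer Problem 2 down to polylogarithmic degree, even when the gap is as small as a negative power of $\log v$.

\begin{theorem}\label{thmgraph}
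There is a constant $C$ with the following property. Let $G$ be a $d$-regular graph of order $v\ge3$ with gap at least $\kappa>0$, and suppose that
\[
d\ge\Lambda:=(\kappa^{-1}\log v)^C .
\]
Let $F_1,\ldots,F_{\lfloor d/2\rfloor}$ be $2$-regular graphs of order $v$ and girth at least $\Lambda$, all bipartite if $G$ is bipartite. Then $G$ decomposes into $F_1,\ldots,F_{\lfloor d/2\rfloor}$ and, if $d$ is odd, a perfect matching. In particular, $G$ has a hamiltonian decomposition if $d$ is even.
\end{theorem}

\begin{theorem}\label{thmdigraph}
With $C$ and $\Lambda$ as above, let $D$ be a $d$-regular digraph of order $v\ge3$ with gap at least $\kappa>0$ and $d\ge\Lambda$. Let $F_1,\ldots,F_d$ be $1$-regular digraphs of order $v$ all of whose cycles have length at least $\Lambda$. Then $D$ decomposes into $F_1,\ldots,F_d$.
\end{theorem}

\begin{theorem}\label{thmpolygon}
There is $s_0$ such that the following hold for every generalized $n$-gon $\G$ of order $s\ge s_0$, $n\ge3$, with $p$ points.
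\begin{enumerate}
\item $\G$ contains a $k$-gon for all $k$, $n\le k\le p$.
\item The Levi graph of $\G$ decomposes into any $\lfloor (s+1)/2\rfloor$ bipartite $2$-regular graphs of order $2p$ and girth at least $(\log s)^{2C}$ and, if $s$ is even, a perfect matching.
\end{enumerate}
\end{theorem}

Thus Problem 1 has a positive answer with at most finitely many exceptions. Our $s_0$ is very large, and we do not settle the quadrangles and hexagons of small order. The girth bound in Theorem \ref{thmgraph} cannot be replaced by a constant: there are Ramanujan graphs of polylogarithmic degree whose girth has order $\log v/\log\log v$ \cite{LPS}. A large regular tournament has gap at least $1/4$, so Theorem \ref{thmdigraph} also gives a new proof of Kelly's conjecture for large orders, without the regularity lemma.

The following observation lets us alter a decomposition without leaving any edge unused.

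\begin{remark}\label{remtheta}
Let $P_1,P_2,P_3$ be internally disjoint paths of even length from a vertex $u$ to a vertex $u'$. We call their union a {\it theta}. Take colors and indices modulo $3$, and color the edges of $P_a$ alternately $a+1$ and $a+2$, starting from $u$. The edges of color $a$ then form a perfect matching of the cycle $P_{a+1}\cup P_{a+2}$. To {\it flip} the theta is to exchange the two colors on each path. After a flip, the edges of color $a$ form the other perfect matching of the same cycle.
\end{remark}

We first use thetas to decompose digraphs whose vertices are arranged in cyclically ordered layers. We then split an arbitrary expander exactly into such digraphs. Several ideas are borrowed. Sorting networks were used to link paths in \cite{KLOP,HMMP,DMMPS}, and exchanges of edges between factors appear in \cite{KO}. Random layered partitions were used for approximate decompositions in \cite{FKL,FLS}. Reserving a structure to take up a small remainder is the absorbing method, as in \cite{KO,GJKKO}. Our contributions are a switch that changes the cycle structure of exactly one factor (Construction \ref{conswitch}), and the way the remainder is absorbed (Lemma \ref{lemsplit}).

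%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Subgraphs of Expanders}

In this section and the next two, $L$ is a sufficiently large integer, all graphs and digraphs have at most $2^L$ vertices, and
\[
R=L^4,\qquad K=L^{33},\qquad \varepsilon=K^{-25}.
\]
We write $x=(1\pm\delta)y$ for $|x-y|\le\delta y$. An event is {\it likely} if it fails with probability at most $e^{-L^2}$. Any $2^{O(L)}$ likely events hold together with probability $1-o(1)$.

We use two forms of the Chernoff bound, with $0<\delta\le1$. Let $Y$ be a sum of independent random variables with values in $[0,w]$, or the sum of a sample drawn without replacement from a list of numbers in $[0,w]$. Except with probability at most $2e^{-L^3}$ we have \cite{Hoef}
\begin{equation}\label{eqchernoff}
|Y-\mathbb EY|\le\delta\,\mathbb EY+3wL^3/\delta .
\end{equation}
Let $Y$ be the sum of a sample drawn without replacement from a list of positive semidefinite matrices of order at most $2^L$ and norm at most $w$. Except with probability at most $2^Le^{-L^3}$ we have, by \cite[Theorem 2.2]{Tr11},
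\begin{equation}\label{eqmatrix}
\|Y\|\le(1+\delta)\|\mathbb EY\|+3wL^3/\delta .
\end{equation}

\begin{definition}
A graph is a {\it $(\Delta,c)$-expander} if at least $c\Delta|S|$ edges leave every set $S$ of at most half of its vertices. A function on the vertices of a bipartite graph is {\it balanced} if it has the same sum on the two sides.
\end{definition}

If we delete vertices and edges of a $(\Delta,c)$-expander so that each surviving vertex loses at most $\delta\Delta$ edges, we obtain a $(\Delta,c-\delta)$-expander. We use this without comment. We also use two standard facts, see \cite{HLW}. If $\mu$ is the second smallest Laplacian eigenvalue of a graph, then at least $\mu|S|/2$ edges leave every set $S$ of at most half of the vertices. Conversely, the second largest eigenvalue of a $\Delta$-regular $(\Delta,c)$-expander is at most $(1-c^2/2)\Delta$.

\begin{lemma}\label{lemdegrees}
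Let $H$ be a bipartite $(\Delta,c)$-expander with all degrees $(1\pm\delta)\Delta$, and let $0<\alpha\le1-2\delta/c$. If $h$ is a balanced integer-valued function with all values $(1\pm\delta)\alpha\Delta$, then $H$ has a spanning subgraph with degree function $h$.
\end{lemma}

\begin{proof}
The function $\varphi=h-\alpha\deg_H$ is balanced, and $|\varphi|\le2\delta\alpha\Delta$. Regard it as a supply on one side and a demand on the other, and give each edge capacity $2\delta\alpha/c$ in either direction. If $S$ is the smaller part of a cut, then the net supply of $S$ has absolute value at most $2\delta\alpha\Delta|S|$, which is at most the capacity of the cut. By the max-flow min-cut theorem there are numbers $x_e$ with $|x_e|\le2\delta\alpha/c$ and $\sum_{e\ni u}x_e=\varphi(u)$ for every vertex $u$. The weights $\alpha+x_e$ lie in $[0,1]$ and sum to $h(u)$ at each $u$. The incidence matrix of a bipartite graph is totally unimodular, so there are weights in $\{0,1\}$ with the same sums.
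\end{proof}

We often regard the arcs from a set $U$ to a disjoint set $W$ as a bipartite graph.

\begin{lemma}\label{lemsample}
Let $X,X'$ be equal or disjoint sets of $N$ vertices in a digraph. Suppose that the matrix $A$ of arcs from $X$ to $X'$ has all row and column sums equal to $d\ge K^{109}$, and that $\sigma_2(A)\le(1-\frac1{2L})d$. Let
\[
N/K^3\le M\le N/K,\qquad 0<q\le1,\qquad \Delta=qdM/N\ge K^{51}.
\]
Choose uniformly at random disjoint sets $U\subset X$ and $W\subset X'$ of prescribed sizes, both $(1\pm\varepsilon)M$. Form $H$ by keeping each arc from $U$ to $W$ independently with probability $q$. It is likely that $H$ is a $(\Delta,\frac1{16L})$-expander with all degrees $(1\pm3\varepsilon)\Delta$.
\end{lemma}

\begin{proof}
Let $H_0$ be the graph of all arcs from $U$ to $W$, and put $\Delta_0=dM/N$. Since $\varepsilon^2\Delta\ge K$, we may assume, by \eqref{eqchernoff} with $\delta=\varepsilon/4$, that the degrees of $H_0$ are $(1\pm2\varepsilon)\Delta_0$ and those of $H$ are $(1\pm3\varepsilon)\Delta$.

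Let $B=A-(d/N)J$, where $J$ is the all-one matrix. Then $\|B\|=\sigma_2(A)$, and every row and column of $B$ has squared length at most $d$. Let $B_U$ consist of the rows of $B$ in $U$, and $B_{UW}$ of the columns of $B_U$ in $W$. Apply \eqref{eqmatrix} to $B_U^TB_U$, which is a sum of rank one matrices over $U$. Then, with $U$ fixed, apply it to $B_{UW}B_{UW}^T$, which is such a sum over $W$. We obtain
\begin{align*}
\|B_U\|^2&\le(1+\varepsilon)\frac{|U|}{N}\|B\|^2+\frac{3dL^3}\varepsilon,\\
\|B_{UW}\|^2&\le(1+\varepsilon)\frac{|W|}{N-|U|}\|B_U\|^2+\frac{3dL^3}\varepsilon .
\end{align*}
As $\Delta_0\ge d/K^3$, it follows that
\[
\|B_{UW}\|\le\Bigl(1-\frac1{2L}+O(1/K)\Bigr)\Delta_0\le\Bigl(1-\frac1{3L}\Bigr)\Delta_0 .
\]
The biadjacency matrix of $H_0$ differs from $B_{UW}$ by a matrix of rank one, so this also bounds the second largest eigenvalue of $H_0$. By Weyl's inequality, the second smallest Laplacian eigenvalue of $H_0$ is at least $(\frac1{3L}-2\varepsilon)\Delta_0\ge\Delta_0/(4L)$. So $H_0$ is a $(\Delta_0,\frac1{8L})$-expander.

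Given such an $H_0$ and a set $S$ of at most half of its vertices, the probability that fewer than $\Delta|S|/(16L)$ edges of $H$ leave $S$ is at most $\exp(-\Delta|S|/(64L))$. There are at most $2^{Lj}$ sets of size $j$, and a union bound finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cycles in Layered Digraphs}

\begin{definition}
A {\it chain} of length $\ell$ and degree $\rho\ge L^{20}$ consists of disjoint {\it layers} $V_0,\ldots,V_\ell$ of a common size $m$ and, between each two consecutive layers, a $\rho$-regular bipartite $(\rho,\frac1{40L})$-expander. A {\it ribbon} consists of one perfect matching from each of these $\ell$ graphs. It is a union of $m$ disjoint paths, its {\it strands}, and it induces a bijection $V_0\to V_\ell$.
\end{definition}

An {\it itinerary} is a sequence of layers in which each term is next to the preceding one. It may go back and forth.

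\begin{lemma}\label{lemwalk}
Fix an itinerary with $t\ge4R$ steps, and vertices $x,y$ in its first and last layers. There are walks $x=w_0,w_1,\ldots,w_t=y$ following the itinerary, and one chosen uniformly at random has the following properties.
\begin{enumerate}
\item If $0<i<t$, then $\mathbb P(w_i=u)\le3/\rho$ for every vertex $u$.
\item If $0<i<j<t$, then $\mathbb P(w_i=w_j)\le3/\rho$.
\item If $x$ and $y$ are themselves random, and neither takes any value with probability more than $q$, then no $w_i$ takes any value with probability more than $3q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_{ij}$ be the transition matrix from time $i$ to time $j$ of the simple random walk along the itinerary. The matrix of each step is doubly stochastic, with second singular value at most $1-1/(3200L^2)$. If $j-i\ge R$, then every entry of $Q_{ij}$ therefore differs from $1/m$ by at most $\exp(-L^2/3200)\le1/(2m)$. In particular the walks exist.

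For the moment assume only that $t\ge2R$. We have
\[
\mathbb P(w_i=u)=Q_{0i}(x,u)\,Q_{it}(u,y)/Q_{0t}(x,y).
\]
This is at most $3Q_{0i}(x,u)$ if $i\le t/2$, and at most $3Q_{it}(u,y)$ if $i\ge t/2$. For $0<i<t$ both matrices have entries at most $1/\rho$, which gives (1). They are doubly stochastic, which gives (3). In (2) we may assume by symmetry that $i\le t/2$. Given $w_i$, the rest of the walk is uniform and has at least $2R$ steps, so (1) applies to it.
\end{proof}

\begin{construction}\label{conswitch}
Put $\ell_0=3(4R+1)$. We describe a $3$-edge-colored graph, the {\it switch}, whose vertices are assigned to layers $V_0,\ldots,V_{\ell_0}$.

For $j=1,2,3$ place a theta $\Theta_j$ between the {\it left} layer $V_{j(4R+1)-1}$ and the {\it right} layer $V_{j(4R+1)}$, with both branch vertices on the left. Its paths $P_1,P_2,P_3$ have lengths $4R+2$, $4R$, $4R$, and are colored as in Remark \ref{remtheta}. Thus $\Theta_j$ has $k_a$ edges of color $a$, where $k_1=4R$ is even and $k_2=k_3=4R+1$ is odd.

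Fix a color $a$. Let $\gamma$ be the permutation $i\mapsto i+1$ of $\mathbb Z/k_a\mathbb Z$. Let $\tau$ be the transposition $(0\ 1)$ if $a=1$, and the identity otherwise. Each of
\[
\gamma_1=\gamma,\qquad \gamma_2=\gamma,\qquad \gamma_3=\tau\gamma^{-2}
\]
is a $k_a$-cycle. Indeed, $\gamma^{-2}$ is a single cycle when $k_a$ is odd, and when $k_a$ is even it has two cycles, which $\tau$ joins. Note that $\gamma_3\gamma_2\gamma_1=\tau$.

Label the edges of color $a$ in $\Theta_j$, and their ends, by $\mathbb Z/k_a\mathbb Z$. By Remark \ref{remtheta} we can do this so that, after a flip, color $a$ joins the left end $i$ to the right end $\gamma_j(i)$. For $j=1,2$ and every $i$, join the right end $i$ of $\Theta_j$ to the left end $i$ of $\Theta_{j+1}$ by a path of color $a$. Do this for all three colors. Finally, join two vertices $x,y$ of $V_0$, by paths of color $1$, to the left ends labeled $0$ and $1$ for color $1$ in $\Theta_1$. All these {\it connecting paths} have length $4R$, move forward through the layers, and have new interior vertices.

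The switch has $O(R^2)$ vertices, hence at most $L^9$. Each color class is a union of disjoint paths moving forward through the layers. Flipping all three thetas preserves this property and the vertex set of each color class. The paths of color $1$ starting at $x$ and $y$ exchange their last vertices, and every other path of any color keeps both of its ends.
\end{construction}

\begin{lemma}\label{lemstage}
In a chain of length $\ell_0$, let $t\ge1$ disjoint pairs of vertices of $V_0$ be given. There are three edge-disjoint ribbons and a set $\mathcal S$ of at least $t/L^{22}$ of the pairs with the following property. For every $\mathcal S'\subset\mathcal S$, the union of the ribbons can be partitioned again into three ribbons, so that the first bijection is preceded by the transpositions in $\mathcal S'$ and the other two bijections are unchanged.
\end{lemma}

\begin{proof}
Take a maximal family of vertex-disjoint copies of the switch in the chain, each having one of the given pairs as $\{x,y\}$. Suppose that it has fewer than $t/L^{19}$ members, so that they cover a set $Z$ of fewer than $t/L^{10}$ vertices.

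Map the switch into the chain at random, as follows. Choose $\{x,y\}$ uniformly among the $t$ pairs, and the six branch vertices independently and uniformly in their layers. Then choose the nine paths of the thetas, and after them the connecting paths, as uniform walks between the ends already chosen. By parts (1) and (2) of Lemma \ref{lemwalk}, two given vertices of the switch have the same image with probability at most $3/\rho$. So the map fails to be injective with probability at most $3L^{18}/\rho$. Since $t\le m$, two applications of part (3) show that a given vertex has a given image with probability at most $9/t$. So the image meets $Z$ with probability at most $9L^9|Z|/t\le9/L$. Hence some copy of the switch avoids $Z$, which contradicts maximality.

Thus the family has at least $t/L^{19}$ members. Distribute them independently and uniformly among $L^3$ classes. By \eqref{eqchernoff} with $w=L^9$, we may assume that every vertex has, in each adjacent layer, at most $2\rho/L^3$ neighbors covered by any one class. Keep a largest class, and let $\mathcal S$ be its set of pairs.

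Between two consecutive layers the kept switches form three edge-disjoint matchings, one of each color. We extend them in turn to edge-disjoint perfect matchings. To extend one, delete the vertices it covers and all edges that currently have one of the other two colors. Each surviving vertex loses at most $3\rho/L^3$ edges, and the two sides still have equal size. Lemma \ref{lemdegrees}, with $h=1$ and $\alpha=1/\rho$, gives a perfect matching of what remains.

The colors now form three ribbons. Flipping the thetas in the switches that belong to $\mathcal S'$ has the required effect.
\end{proof}

\begin{lemma}\label{lemadjust}
A chain of length $L^{30}$ contains three edge-disjoint ribbons with the following property. For every bijection $\beta$ from the first layer to the last, their union can be partitioned again into three ribbons, so that the first induces $\beta$ and the other two bijections are unchanged.
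\end{lemma}

We call the first ribbon of such a triple {\it adjustable}.

\begin{proof}
Since $m\le2^L$, Batcher's sorting network \cite{Bat} on $m$ inputs has depth at most $L^2$. So there are sets $\mathcal M_1,\ldots,\mathcal M_{L^2}$, each consisting of disjoint transpositions of $\{1,\ldots,m\}$, such that every permutation can be written as $\pi_{L^2}\cdots\pi_1$ with $\pi_j$ a product of some members of $\mathcal M_j$.

We build the ribbons from left to right in stages of length $\ell_0$, and we number the strands of the first ribbon $1,\ldots,m$. Treat $\mathcal M_1,\mathcal M_2,\ldots$ in this order. While treating $\mathcal M_j$, apply Lemma \ref{lemstage} to the current ends of those pairs of strands in $\mathcal M_j$ that have not yet been served, and declare the pairs in $\mathcal S$ served. As $(1-L^{-22})^{L^{23}}m<1$, all pairs are served after at most $L^{23}$ stages. The total length used is at most $L^{25}\ell_0\le L^{30}$, and we continue to the last layer with any three edge-disjoint ribbons. By choosing the sets $\mathcal S'$ in the stages we can apply any permutation to the strands of the first ribbon, without changing the other two bijections.
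\end{proof}

Next we close the layers into a ring. To treat bipartite and non-bipartite graphs together, fix $g\in\{1,2\}$ and a vertex set partitioned into $g$ parts $X_i$, $i\in\mathbb Z/g\mathbb Z$, each of size $N\ge K^{110}$. Put
\[
m=\lfloor N/(K+\tfrac12)\rfloor,\qquad z=N-Km,
\]
so that $m/3\le z\le2m/3$.

\begin{definition}
A {\it frame} is a partition of the vertex set into sets $V_0,\ldots,V_{gK-1}$ of size $m$ and $Z_0,\ldots,Z_{g-1}$ of size $z$, with $V_i\subset X_i$ and $Z_i\subset X_i$, together with subsets $V'\subset V_{gK-1}$ and $V''\subset V_0$ of size $z$. Its {\it blocks} are the pairs
\[
(V_i,V_{i+1})\quad(0\le i<gK-1),\qquad (V_{gK-1}\setminus V',\,V_0\setminus V''),
\]
and the pairs of consecutive terms of the sequence $V',Z_0,\ldots,Z_{g-1},V''$. For a block $b=(U_b,W_b)$, we call the vertices of $U_b$ its {\it tails} and those of $W_b$ its {\it heads}. An arc {\it lies in} $b$ if it goes from $U_b$ to $W_b$.

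A digraph is {\it layered of degree $\rho$} if $\rho\ge K$ and, for some frame, every arc lies in a block and the arcs lying in each block form a $\rho$-regular $(\rho,\frac1{20L})$-expander.
\end{definition}

In a frame, every vertex is a tail of exactly one block and a head of exactly one block. There are at most $3K$ blocks, and $N/(4K)\le|U_b|=|W_b|\le N/K$ for each of them.

\begin{lemma}\label{lemlayered}
Let $F_1,\ldots,F_\rho$ be $1$-regular digraphs of order $gN$ whose cycle lengths are multiples of $g$ and at least $L^{67}$. Every layered digraph of degree $\rho$ decomposes into $F_1,\ldots,F_\rho$.
\end{lemma}

\begin{proof}
Divide the first $L^{32}$ blocks $(V_i,V_{i+1})$ into $L^2$ chains of length $L^{30}$. From each chain remove, one after another, $\lceil\rho/L^2\rceil$ triples of ribbons as in Lemma \ref{lemadjust}. This is possible because the degree drops by at most $4\rho/L^2$ in total, so that what remains is always a chain. By K\"onig's theorem, the rest of each chain splits into ribbons, and every other block splits into $\rho$ perfect matchings.

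Number the ribbons of each chain, and the matchings of each other block, by $1,\ldots,\rho$. There are at least $\rho$ adjustable ribbons altogether, so we can arrange that every number is given to an adjustable ribbon. The arcs numbered $j$ form a spanning $1$-regular digraph $D_j$. Its cycle lengths depend on its ribbons only through their bijections. Hence adjusting a ribbon of $D_j$ does not change the isomorphism type of any other $D_{j'}$, and it is enough to make a single $D_j$ isomorphic to $F_j$.

Cut the cycles of $D_j$ at the last layer of one of its adjustable ribbons. This gives $m$ segments, each going once around the frame. Exactly $z$ of them have length $g(K+1)$, and the others have length $gK$. By adjusting the ribbon we can make the segments follow one another according to any permutation.

Let the cycles of $F_j$ have lengths $ga_1,\ldots,ga_t$. Then $\sum a_i=N$ and $a_i\ge3(K+1)^2$. Since $N\le(K+1)m$, we get $t\le m/(3(K+1))$. Therefore
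\[
\sum_i\Bigl\lceil\frac{a_i}{K+1}\Bigr\rceil\le m-\frac{m-z}{K+1}+t\le m\le m+\frac zK-t\le\sum_i\Bigl\lfloor\frac{a_i}K\Bigr\rfloor .
\]
Each interval $[a_i/(K+1),a_i/K]$ contains an integer, so we can choose integers $c_i$ in these intervals with $\sum c_i=m$. Then $0\le a_i-Kc_i\le c_i$ and $\sum(a_i-Kc_i)=z$. Form the $i$th cycle from $c_i$ segments, of which $a_i-Kc_i$ are long. Its length is $ga_i$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cycles in Expanders}

We keep the parts $X_i$ of the previous section. An arc or a block has {\it type} $i$ if it goes from $X_i$ to $X_{i+1}$. Let $D$ be a $d$-regular digraph in which every arc has a type, and let $A_i$ be the $N\times N$ matrix of its arcs of type $i$. We assume that
\begin{equation}\label{eqhyp}
d\ge K^{110}\qquad\text{and}\qquad\sigma_2(A_i)\le(1-1/L)d\quad\text{for all }i.
\end{equation}
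Our aim is to decompose $D$ into layered digraphs. They will come from random frames.

\begin{construction}\label{conframes}
Let $D'$ be a spanning $d'$-regular subdigraph of $D$ with $d'\ge(1-K^{-2})d$. Its matrices differ from the $A_i$ by at most $d/K^2$ in norm, so Lemma \ref{lemsample} applies to them. Let $T\le K^{52}$ and $\rho\ge K^{51}$. Choose $T$ frames independently and uniformly at random, and for each of their blocks $b$ put
\[
q_b=\frac{\rho N}{d'|U_b|}.
\]
We use the construction only when it is likely that
\begin{equation}\label{eqload}
\sum_{b\,:\ e\text{ lies in }b}q_b\le1\qquad\text{for every arc $e$ of }D'.
\end{equation}
When \eqref{eqload} holds, give each arc of $D'$, independently of the others, to at most one of the blocks in which it lies, choosing $b$ with probability $q_b$. Let $H_b$ be the graph of the arcs given to $b$.

By Lemma \ref{lemsample}, with probability $1-o(1)$ every $H_b$ is a $(\rho,\frac1{16L})$-expander with degrees $(1\pm3\varepsilon)\rho$. By Lemma \ref{lemdegrees}, it then has a regular spanning subgraph $G_b$ of degree
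\[
\rho^*=\lfloor(1-100L\varepsilon)\rho\rfloor .
\]
In passing from $H_b$ to $G_b$, each vertex loses at most $K\varepsilon\rho$ edges. So the graphs $G_b$ of each frame form a layered digraph of degree $\rho^*$, and these $T$ digraphs are arc-disjoint.
\end{construction}

\begin{lemma}\label{lemsplit}
If \eqref{eqhyp} holds, then $D$ decomposes into spanning layered digraphs.
\end{lemma}

\begin{proof}
The proof has four steps.

\medskip

\noindent\textbf{(a)} {\it The reserve.} Apply Construction \ref{conframes} to $D$ with $T=K^2$ and $\rho=d/K^4$. Condition \eqref{eqload} always holds, since each frame contributes at most $4K\rho/d$ to the sum. Number these frames $1,\ldots,K^2$, and call them and their blocks {\it reserved}. There are at most $3K^3$ reserved blocks. We may assume the following three properties.
\begin{enumerate}
\item[(i)] Every arc of $D$ lies in a block of one of the frames $3,\ldots,K^2$.
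\item[(ii)] Any three reserved blocks of one type, from different frames, have at least $N/(100K^3)$ common tails.
\item[(iii)] Let $b,b'$ be reserved blocks of one type from different frames. The subgraph $H_{bb'}$ of $H_b$ between $U_b\cap U_{b'}$ and $W_b\cap W_{b'}$ has sides of size $(1\pm\varepsilon)|U_b||U_{b'}|/N$. It is a $(\Delta,\frac1{16L})$-expander with degrees $(1\pm3\varepsilon)\Delta$, where $\Delta=\rho|U_{b'}|/N\ge d/(4K^5)$.
\end{enumerate}
Indeed, an arc lies in some block of a random frame with probability at least $(K-1)m^2/N^2\ge1/(2K)$, so (i) is likely. Property (ii) and the sizes in (iii) follow from \eqref{eqchernoff}. Given their sizes, $U_b\cap U_{b'}$ and $W_b\cap W_{b'}$ are uniformly random disjoint sets, so the rest of (iii) follows from Lemma \ref{lemsample}.

\medskip

\noindent\textbf{(b)} {\it Almost all other arcs.} Remove the $K^2$ reserved layered digraphs from $D$. This leaves a regular digraph $D'$ of degree $d'\ge(1-K^{-2})d$. Apply Construction \ref{conframes} to $D'$, with $T_1=K^{52}$ and $\rho_1=d'/((1+\varepsilon)T_1)$ in place of $T$ and $\rho$.

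To check \eqref{eqload}, fix an arc $e$. Let a frame contribute $N/|U_b|$ if $e$ lies in its block $b$, and $0$ if $e$ lies in none of its blocks. This contribution is at most $4K$. Its mean is $1$ if $g=2$, and $N/(N-1)$ if $g=1$. By \eqref{eqchernoff}, it is likely that for every $e$ the $T_1$ contributions sum to at most $(1+\varepsilon)T_1$, which is \eqref{eqload}.

We obtain $T_1$ further layered digraphs, which will not be changed. The arcs still unused form an $r$-regular digraph $E$, where
\[
r=d'-T_1\rho_1^*\le K\varepsilon d .
\]

\medskip

\noindent\textbf{(c)} {\it Transfers.} Put $\eta=\lceil K^8\varepsilon d\rceil=\lceil d/K^{17}\rceil$. Let $b,b'$ be as in (iii), and let $\varphi$ be a balanced integer-valued function on their common tails and common heads, with $|\varphi|\le\eta$. To {\it transfer $\varphi$ from $b$ to $b'$} is to exchange arcs that lie in both blocks, so that the degree function of the graph held by $b$ decreases by $\varphi$ and that of the graph held by $b'$ increases by $\varphi$. We claim that any sequence of at most $K^5$ transfers can be carried out, each moving at most $5K\eta$ arcs at any vertex. In total, at most $5K^6\eta\le d/K^{10}$ arcs are then moved at any vertex.

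Consider one transfer in the sequence. The arcs of $H_{bb'}$ that belong to $G_b$ and have never been moved include, at each vertex, all but at most $K\varepsilon\rho+d/K^{10}\le\Delta/K^2$ of the arcs of $H_{bb'}$. So they form a $(\Delta,\frac1{17L})$-expander with degrees $(1\pm1/K)\Delta$. The corresponding statement holds for $H_{b'b}$.

Let $h$ be a balanced integer-valued function that equals $2K\eta$ on the common tails and is as nearly constant as possible on the common heads. By (iii), all values of $h$ and of $h+\varphi$ are $(1\pm1/K)2K\eta$, and $2K\eta\le\Delta/2$. By Lemma \ref{lemdegrees} we can move a subgraph with degrees $h+\varphi$ from $b$ to $b'$, and a subgraph with degrees $h$ from $b'$ to $b$. This proves the claim.

\medskip

\noindent\textbf{(d)} {\it Absorbing $E$.} We treat each type $i$ separately. Functions are now defined on the disjoint union of $X_i$ (the tails) and $X_{i+1}$ (the heads). Below, $b$ ranges over the blocks of type $i$ in frames $3,\ldots,K^2$, and $b'$ ranges over those in frame $1$. Fix one block $b_0$ of type $i$ in frame $2$.

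Using (i), give each arc of $E$ of type $i$ to a block $b$ in which it lies. Let $f_b$ be the degree function of the arcs that $b$ receives. Each $f_b$ is balanced, and $\sum_bf_b$ is the constant $r$. We will move all this excess to frame $1$.

Let $f_{bb'}$ be the restriction of $f_b$ to the tails and heads of $b'$, so that $f_b=\sum_{b'}f_{bb'}$. This function need not be balanced. Let $a_{bb'}$ be its sum over the tails minus its sum over the heads. Then $|a_{bb'}|\le rN$, and
\begin{equation}\label{eqzero}
\sum_{b'}a_{bb'}=0,\qquad\qquad\sum_ba_{bb'}=r|U_{b'}|-r|W_{b'}|=0 .
\end{equation}
By (ii) there is an integer-valued function $\psi_{bb'}$, supported on the common tails of $b$, $b'$ and $b_0$, with sum $a_{bb'}$ and with $|\psi_{bb'}|\le100K^3r$. We transfer
\begin{itemize}
\item $f_{bb'}-\psi_{bb'}$ from $b$ to $b'$, for all $b$ and $b'$;
\item $\sum_{b'}\psi_{bb'}$ from $b$ to $b_0$, for all $b$;
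\item $\sum_b\psi_{bb'}$ from $b_0$ to $b'$, for all $b'$.
\end{itemize}
The functions of the first kind are balanced by the choice of $\psi_{bb'}$, and the others by \eqref{eqzero}. All are bounded in absolute value by $K^7r\le\eta$. Counting all types, there are at most $K^5$ of them, so step (c) applies.

Each block $b$ loses exactly $f_b$, the block $b_0$ gains as much as it loses, and each block $b'$ gains $r$ at every vertex. So the blocks of frame $1$ are now regular of degree $\rho^*+r$, and all other reserved blocks are regular of degree $\rho^*$. These degrees are $(1\pm1/K)\rho$. Every reserved block still holds, at each vertex, all but at most $\rho/K$ of the arcs given to it in step (a), so it has the required expansion. The reserved frames therefore carry layered digraphs again, and every arc of $D$ has been used exactly once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdigraph}]
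Put $L=\lceil4\kappa^{-1}\log v\rceil$. Since $v>d\ge(\log3)^C$, a large enough $C$ makes $L$ as large as we need and gives $\Lambda\ge3K^{110}$. Then \eqref{eqhyp} holds with $g=1$. By Lemma \ref{lemsplit}, $D$ decomposes into layered digraphs, whose degrees sum to $d$. Distribute $F_1,\ldots,F_d$ among them accordingly and apply Lemma \ref{lemlayered}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgraph}]
Choose $L$ and $C$ as in the previous proof. Suppose first that $d$ is odd, so that $v$ is even. Let $S$ be a nonempty set of at most $v/2$ vertices. The number of edges leaving $S$ is at least $|S|(d+1-|S|)\ge d$ if $|S|\le d$, and at least $\kappa d|S|/2\ge d$ otherwise. So $G$ is $d$-edge-connected, and by Tutte's theorem it has a perfect matching. Remove one. In either parity we now have a $2d_0$-regular graph $G_0$, where $d_0=\lfloor d/2\rfloor$, whose adjacency matrix $A$ differs from that of $G$ by at most $1$ in norm.

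Partition the edges of $G_0$ into cycles, and orient each cycle in one of its two directions, independently and uniformly. The result is a $d_0$-regular digraph $D$ with adjacency matrix $(A+Y)/2$. Here $Y=\sum_j\pm Y_j$ with independent signs, and $Y_j$ is a skew-symmetric matrix of norm at most $2$ supported on the vertices of the $j$th cycle. Every vertex is on $d_0$ cycles, so $\|\sum_jY_jY_j^T\|\le4d_0\le2d$. The tail bound for matrix Rademacher series \cite{Tr12} gives
\[
\mathbb P(\|Y\|\ge t)\le2v\,e^{-t^2/(4d)} .
\]
We may therefore assume that $\|Y\|\le4\sqrt{dL}$.

If $G$ is bipartite, let $g=2$ and let $X_0,X_1$ be its sides. Otherwise let $g=1$. In both cases, as $\kappa\ge4/L$,
\[
\sigma_2(A_i)\le\tfrac12\bigl((1-\kappa)d+1+4\sqrt{dL}\bigr)\le(1-1/L)d_0 .
\]
So $D$ satisfies \eqref{eqhyp} with $d_0$ in place of $d$. Orient the cycles of $F_1,\ldots,F_{d_0}$, apply Lemmas \ref{lemsplit} and \ref{lemlayered}, and forget the orientations.
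\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cycles in Generalized Polygons}

Let $G$ be the Levi graph of a generalized $n$-gon of order $s$, where $n\in\{3,4,6\}$. It has $2p\le4s^5$ vertices. Its eigenvalues other than the simple eigenvalues $\pm(s+1)$ have absolute value at most $2\sqrt s$, see \cite[Section 6.5]{BCN}. Theorem \ref{thmgraph} will supply the long cycles of $G$. The short ones come directly from the axioms.

\begin{lemma}\label{lemshort}
$G$ contains a $2k$-cycle for all $k$, $n\le k<s/2$.
\end{lemma}

\begin{proof}
Fix a vertex $x$. Suppose that a path with at most $2k$ vertices joins $x$ to a vertex $y$ at distance $n$ from $x$. Choose a neighbor $w$ of $y$ off the path. It is at distance $n-1$ from $x$ and, as the girth is $2n$, exactly $s$ of its neighbors are at distance $n$ from $x$. One of these is off the path. So we can lengthen the path by $2$ while keeping its ends at distance $n$.

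Starting from a shortest path of length $n$, we obtain a path $P$ of length $2k-n$ whose ends $x,y$ are at distance $n$. Through each neighbor of $y$ there is a path of length $n$ from $y$ to $x$. By the girth condition these $s+1$ paths are internally disjoint. One of them avoids the interior of $P$, and it closes $P$ into a $2k$-cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpolygon}]
Let $s$ be large. Then $G$ has gap at least $1/2$, and $(2\log(2p))^C\le(\log s)^{2C}\le s/2$. So part (2) follows from Theorem \ref{thmgraph}.

For part (1), put $k_0=\lceil(\log s)^{2C}\rceil$. If $k<k_0$, use Lemma \ref{lemshort}. If $k_0\le k\le p-k_0$, apply part (2) with each factor consisting of a $2k$-cycle and a $(2p-2k)$-cycle.

Finally, let $k>p-k_0$, and delete any $p-k$ points and any $p-k$ lines from $G$. Every remaining vertex loses at most $k_0$ edges, so we obtain an $(s+1,\frac13)$-expander with two sides of size $k$. By Lemma \ref{lemdegrees}, it has a regular spanning subgraph $G'$ of degree $s+1-6k_0$. The biadjacency matrix of $G'$ differs from a submatrix of that of $G$ by at most $6k_0$ in norm. Its second singular value is therefore at most $2\sqrt s+6k_0$, and $G'$ has gap at least $1/2$. By Theorem \ref{thmgraph}, $G'$ has a hamiltonian cycle, which is a $2k$-cycle of $G$.
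\end{proof}

The two parts of Theorem \ref{thmpolygon} suggest a common strengthening, in which the polygons may be short and need not be grouped into $2$-factors. Our method does not reach it, and we leave it as a conjecture.

\begin{conjecture}
Let $\G$ be a generalized $n$-gon, $n\ge3$, of sufficiently large odd order $s$, with $p$ points. If $n\le k_i\le p$ for all $i$ and $2(k_1+\cdots+k_t)=(s+1)p$, then the flags of $\G$ can be partitioned into a $k_1$-gon, \ldots, a $k_t$-gon.
\end{conjecture}

\end{document}
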